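\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{problem}[definition]{Problem}

\def\F{\mathbb F}
\def\G{\Gamma}
\def\pf{\noindent{\it Proof:} }
\def\epf{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Twisted dual polar graphs and the bipartite\\
$Q$-polynomial distance-regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\G$ denote a bipartite $Q$-polynomial distance-regular graph with diameter $D$. We determine $\G$ up to isomorphism, provided that $D$ exceeds an absolute constant. Besides the cycles, hypercubes, folded cubes, dual polar graphs $D_D(q)$ and Hemmeter graphs, there is exactly one further family. This family is new. We construct it from quadratic forms, for every $q$ that is a power of $2$. From it we obtain two more new families with unbounded diameter. These have the intersection numbers of the half dual polar graphs and the alternating forms graphs. None of the new graphs is vertex-transitive.
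\end{abstract}

\section{Distance-regular graphs}

All our graphs are finite, undirected and simple. Throughout, $q\geq 2$ denotes an integer and
\[
[i]=\frac{q^i-1}{q-1},\qquad\qquad i=0,1,\ldots
\]
Let $\G$ denote a connected graph with distance function $\partial$ and diameter $D$. For a vertex $x$ let $\G_i(x)$ denote the set of vertices at distance $i$ from $x$, and abbreviate $\G(x)=\G_1(x)$.

\begin{definition}\rm
We call $\G$ {\it distance-regular} whenever there exist integers $c_i,a_i,b_i$ $(0\le i\le D)$ such that for all $x$, each $y\in\G_i(x)$ has exactly $c_i,a_i,b_i$ neighbors in $\G_{i-1}(x)$, $\G_i(x)$, $\G_{i+1}(x)$ respectively. These integers are the {\it intersection numbers} of $\G$. Such a graph is {\it $Q$-polynomial} whenever the primitive idempotents of its adjacency matrix have an ordering $E_0,\ldots,E_D$ in which $E_i$ is an entrywise polynomial of degree $i$ in $E_1$.
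\end{definition}

\noindent The $Q$-polynomial property depends only on the intersection numbers. Our general references are \cite{BCN}, \cite{DKT}. If $\G$ is bipartite, then the relation $\partial=2$ makes each color class into a graph, called a {\it halved graph} of $\G$. The same relation makes $\G_D(x)$ into a graph, which we denote by $\G^2_D(x)$.

\medskip
\noindent Bannai's problem is to classify the $Q$-polynomial distance-regular graphs with sufficiently large diameter \cite{BI}. This problem gave rise to the theory of tridiagonal pairs \cite{ITT}, since each irreducible module for the subconstituent algebra of such a graph carries a tridiagonal pair. Ito and Terwilliger \cite{IT} showed that a tridiagonal pair whose two eigenvalue sequences are geometric affords an action of the quantum affine algebra for $sl_2$. This line of work led to the classification of tridiagonal pairs over an algebraically closed field \cite{INT}. Here we return to the graphs, and solve Bannai's problem in the bipartite case.

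\section{The dual polar graphs and the Hemmeter graphs}

\begin{definition}\label{def:V}\rm
Let $\F$ denote a field with $q$ elements and let $n\geq 2$. Let $V$ denote a vector space over $\F$ with basis $e_1,\ldots,e_n,e'_1,\ldots,e'_n$ and quadratic form
\[
\kappa\Bigl(\sum_i s_ie_i+t_ie'_i\Bigr)=\sum_i s_it_i .
\]
A vector or subspace is {\it singular} whenever $\kappa$ vanishes on it. A {\it generator} is a singular subspace of dimension $n$. The {\it dual polar graph} $D_n(q)$ has the generators as vertices, with $W,W'$ adjacent whenever $\dim (W\cap W')=n-1$.
\end{definition}

\noindent The graph $D_n(q)$ is bipartite and $Q$-polynomial, with diameter $n$ and $c_i=[i]$. The dual polar graphs $B_n(q)$ and $C_n(q)$ are defined in the same way, using a quadratic form in dimension $2n+1$ and a symplectic form in dimension $2n$. They are isomorphic when $q$ is even.

The {\it extended bipartite double} of a graph $\Delta$ has two vertices $x^+,x^-$ for each vertex $x$ of $\Delta$, with $x^+,y^-$ adjacent whenever $x,y$ are equal or adjacent. For $\Delta=B_{D-1}(q)$ this gives $D_D(q)$. For $\Delta=C_{D-1}(q)$ with $q$ odd it gives the {\it Hemmeter graph}, a second graph with the intersection numbers of $D_D(q)$ \cite{BH}, \cite[Section 9.4]{BCN}.

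\medskip
\noindent We will use two theorems of Caughman.

\begin{theorem}\label{thm:C}
Let $\G$ denote a bipartite $Q$-polynomial distance-regular graph with diameter $D\geq 4$.
\begin{enumerate}
\item[\rm (i)] {\rm \cite{C2}} Assume $D\geq 12$. Then $\G$ is the $2D$-cycle, the $D$-cube, or the folded $2D$-cube, or else there exists an integer $q\geq 2$ such that $c_i=[i]$ for $0\le i\le D$.
\item[\rm (ii)] {\rm \cite{C1}} For each vertex $x$ the graph $\G^2_D(x)$ is distance-regular, and its intersection numbers are determined by those of $\G$.
\end{enumerate}
\end{theorem}

\noindent Miklavi\v c \cite{Mik} extended (i) to $D\geq 9$. These results leave open whether $q$ is a prime power, and which graphs have $c_i=[i]$.

\section{The twisted dual polar graphs}

\begin{definition}\label{def:tw}\rm
With reference to Definition \ref{def:V}, assume $q$ is even and put $D=n+1$. Define a bilinear form $\beta$ on $V$ by
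\[
\beta\Bigl(\sum_i s_ie_i+t_ie'_i,\ \sum_i \tilde s_ie_i+\tilde t_ie'_i\Bigr)=\sum_i s_i\tilde t_i .
\]
The {\it twisted dual polar graph} $\widetilde D_D(q)$ has two sorts of vertices:
\begin{enumerate}
\item[(i)] the generators $W$;
\item[(ii)] the pairs $(W,g)$, where $W$ is a generator and $g$ is a quadratic form on $W$ such that $g(u+v)=g(u)+g(v)+\beta(u,v)$ for all $u,v\in W$.
\end{enumerate}
Two generators are adjacent as in $D_n(q)$. Each pair $(W,g)$ is adjacent to $W$. Pairs $(W,g)$, $(W',g')$ are adjacent whenever $W,W'$ are adjacent and $g,g'$ agree on $W\cap W'$. There are no other edges.
\end{definition}

\noindent Our two main results are as follows.

\begin{theorem}\label{thm:new}
Let $q$ denote a power of $2$, let $D\geq 5$, and put $\G=\widetilde D_D(q)$. Then each of the following is a $Q$-polynomial distance-regular graph that is not vertex-transitive:
\begin{enumerate}
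\item[\rm (i)] the graph $\G$, which has the intersection numbers of $D_D(q)$;
\item[\rm (ii)] a suitable halved graph of $\G$, which has the intersection numbers of the half dual polar graph;
\item[\rm (iii)] the graph $\G^2_D(x_0)$ for a suitable vertex $x_0$, which has the intersection numbers of the graph of alternating forms on $\F^D$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:main}
There exists an absolute constant $D_0$ such that for $D\geq D_0$, the bipartite $Q$-polynomial distance-regular graphs with diameter $D$ are precisely the following:
\begin{enumerate}
\item[\rm (i)] the $2D$-cycle, the $D$-cube, and the folded $2D$-cube;
\item[\rm (ii)] the dual polar graph $D_D(q)$, for $q$ a prime power;
\item[\rm (iii)] the Hemmeter graph, for $q$ an odd prime power;
\item[\rm (iv)] the twisted dual polar graph $\widetilde D_D(q)$, for $q$ a power of $2$.
\end{enumerate}
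\end{theorem}

\noindent We prove Theorem \ref{thm:new} in Sections 4--6 and Theorem \ref{thm:main} in Sections 7--11. The constant $D_0$ does not depend on $q$. It is effective, but we have not computed it.

\begin{remark}\rm
To our knowledge, the only families of unbounded diameter previously known with the intersection numbers in Theorem \ref{thm:new} are the dual polar, Hemmeter, half dual polar, Ustimenko, alternating forms and quadratic forms graphs \cite{DKT}. These are all vertex-transitive, so our three families are new. The closest precedent is the twisted Grassmann graph of van Dam and Koolen \cite{DK}, which also has two sorts of vertices.
\end{remark}

\begin{remark}\rm
The vertices of $\widetilde D_D(q)$ at distance $D$ from the generator $\langle e'_1,\ldots,e'_n\rangle$ correspond to the quadratic forms on $\F^n$, and give Egawa's quadratic forms graph \cite{Eg}. For $q=2$ the pairs $(W,g)$ correspond to a well-known set of lines in $\mathbb R^{2^n}$ attached to an extraspecial $2$-group \cite{CCKS}. In that case the obstruction in Lemma \ref{lem:nonflat} is a relative of Griess's nonsplit extensions \cite{Gr} and of Mermin's square \cite{Mer}.
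\end{remark}

\begin{remark}\rm
The graphs in Theorem \ref{thm:new}(iii) have classical parameters with $b=q^2$ and $\alpha=b-1$. So by \cite{IT2} their tridiagonal pairs are, up to affine transformation, of the kind studied in \cite{IT}.
\end{remark}

\section{Twists}

In this section we place Definition \ref{def:tw} in a more general setting. We refer to Definition \ref{def:V}, with $q$ any prime power. An $\F$-valued function $f$ is called {\it homogeneous} whenever $f(\lambda v)=\lambda f(v)$ for all $\lambda\in\F$.

\begin{definition}\label{def:twist}\rm
A {\it twist} $F$ assigns to each generator $W$ a coset $F_W$ of the dual space $W^*$ in the space of homogeneous functions on $W$, such that $f-f'$ is linear on $W\cap W'$ for all generators $W,W'$ and all $f\in F_W$, $f'\in F_{W'}$. The graph $\G(F)$ has as vertices the generators $W$ and the pairs $(W,f)$ with $f\in F_W$. Adjacency is as in Definition \ref{def:tw}.
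\end{definition}

\noindent The twists form a vector space. We call $F$ {\it trivial} whenever there exists a homogeneous function $h$ on the set of singular vectors such that $h|_W\in F_W$ for all $W$. Up to isomorphism, $\G(F)$ is unchanged if we add a trivial twist to $F$ or multiply $F$ by a nonzero scalar.

Assume for the moment that $q$ is even. Since $\beta(v,v)=\kappa(v)$, the form $\beta$ is alternating on each generator $W$. So there exist quadratic forms $g$ as in Definition \ref{def:tw}(ii). Let $F^0_W$ consist of their square roots. The difference of two such square roots is additive and homogeneous on their common domain. Therefore $F^0$ is a twist, and $\G(F^0)=\widetilde D_{n+1}(q)$.

\begin{theorem}\label{thm:drg}
For each twist $F$ the graph $\G(F)$ is bipartite and distance-regular, with diameter $n+1$ and $c_i=[i]$. For generators $W,W'$ put $I=W\cap W'$ and $d=n-\dim I$. Then
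\begin{align*}
\partial(W,W')&=d,\qquad\qquad \partial\bigl(W,(W',f')\bigr)=d+1,\\
\partial\bigl((W,f),(W',f')\bigr)&=\begin{cases} d&\text{if $f=f'$ on $I$,}\\ d+2&\text{otherwise.}\end{cases}
\end{align*}
\end{theorem}
\pf Let $\delta$ denote the function given by these formulas. Suppose $\delta(x,y)=i$. We show that exactly $[i]$ neighbors $z$ of $y$ have $\delta(x,z)=i-1$, and that the others have $\delta(x,z)=i+1$. Call the former neighbors {\it closer}.

The generators $W''$ adjacent to $W'$ correspond to the hyperplanes $H=W'\cap W''$ of $W'$. For the $[d]$ hyperplanes that contain $I$, the space $W\cap W''$ contains $I$ with codimension $1$, and $W''=H+(W\cap W'')$. For the other hyperplanes, $W\cap W''=I\cap H$. In either case $(W',f')$ has exactly $q$ neighbors $(W'',f'')$. In particular each vertex has valency $[n]+q^n=1+q[n]=[n+1]$. There are five cases.

\smallskip
\noindent $x=W$, $y=W'$: The closer neighbors are the $[d]$ generators $W''$ with $H\supseteq I$.

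\noindent $x=W$, $y=(W',f')$: They are $W'$ and the $q[d]$ pairs with $H\supseteq I$.

\noindent $x=(W,f)$, $y=W'$: They are the $[d]$ generators with $H\supseteq I$, and the $q^d$ pairs $(W',f')$ with $f'=f$ on $I$.

\noindent $x=(W,f)$, $y=(W',f')$, and $f=f'$ on $I$: For each $H\supseteq I$, exactly one of the $q$ functions $f''$ agrees with $f$ on $W\cap W''$. This gives $[d]$ closer neighbors.

\noindent $x=(W,f)$, $y=(W',f')$, and $f\ne f'$ on $I$: They are $W'$, the $q[d]$ pairs with $H\supseteq I$, and the $q^{d+1}$ pairs for which $H\cap I$ is the kernel of $f-f'$ on $I$. The total is $[d+2]$.

\smallskip
\noindent In each case the remaining neighbors have $\delta(x,z)=i+1$. Since $\delta(x,y)=0$ only for $x=y$, we find $\delta=\partial$. The result follows. \epf

\section{Points, lines, and planes}

We now study an arbitrary graph with the above intersection numbers.

\begin{definition}\label{def:setup}\rm
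Let $\G$ denote a bipartite distance-regular graph with diameter $D\geq 5$ and $c_i=[i]$ for $0\le i\le D$. We do not assume that $q$ is a prime power. Let $k=[D]$ denote the valency. Given a vertex $x$, we call the elements of $\G_1(x)$, $\G_2(x)$, $\G_3(x)$ the {\it points}, {\it lines}, {\it planes} at $x$. A line {\it contains} the points adjacent to it. A plane {\it contains} the lines adjacent to it, and their points. For a line or plane $u$ let $\bar u$ denote its set of points.
\end{definition}

\noindent The following facts are immediate from the intersection numbers. A line has $q+1$ points, a point is on $k-1$ lines, and two points are on exactly $q$ lines. A plane has $[3]$ points and $[3]$ lines, and each of its points is on $q+1$ of its lines. A line and a point not on it lie in exactly $q^2$ planes. Two lines $u,u'$ that have a common point lie in exactly $q+1-|\bar u\cap\bar u'|$ planes.

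We call a plane {\it degenerate} whenever two of its lines have more than one point in common. A nondegenerate plane is a projective plane of order $q$.

\begin{definition}\rm
A {\it quad} is a subgraph isomorphic to $K_{q+1,q+1}$. A path $y,x,z$ is {\it flat} whenever it lies in a quad. An edge is {\it flat} whenever every path of length $2$ that contains it is flat.
\end{definition}

\noindent The path $y,x,z$ is flat if and only if the $q$ lines at $x$ through $y,z$ have the same point set $S$. In this case every line with two points in $S$ has point set $S$. Suppose that all the paths $e,x,z$ are flat for a given edge $xe$. Then the corresponding quads contain every neighbor of $e$, so $xe$ is flat.

\begin{lemma}\label{lem:few}
With reference to Definition \ref{def:setup}, let $y,z$ denote distinct points at $x$. With at most $q^3$ exceptions, each plane that contains $y,z$ has exactly one line through $y,z$. If $y,x,z$ is flat then there are no exceptions. In particular, there are at most $q^3k^2$ degenerate planes at $x$.
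\end{lemma}
\pf Let $p=|\G_2(y)\cap\G_2(z)|$. Counting the paths of length $2$ from $y$ to this set, we obtain $c_2p=c_2(k-2)+b_2(c_3-1)$. So $p=k-2+qb_2$. Exactly $k-2$ of these $p$ vertices are points, so $qb_2$ planes contain $y,z$. For such a plane $w$ let $s(w)$ denote the number of its lines through $y,z$. Then $\sum_w s(w)=qb_2$, so the number of $w$ with $s(w)=0$ is equal to $\sum_{s(w)\geq 2}(s(w)-1)$. Moreover $\sum_w\binom{s(w)}2\le\binom q2(q-1)$, and this sum is zero in the flat case. The result follows. \epf

\noindent The next lemma is an instance of Terwilliger's balanced set condition \cite{Ter}. We give a short proof.

\begin{lemma}\label{lem:bal}
With reference to Definition \ref{def:setup}, let $i\geq 3$ and let $v,v'\in\G_i(x)$ satisfy $\partial(v,v')=2$. Let $s$ denote the number of common neighbors of $v,v'$ in $\G_{i-1}(x)$. Then
\[
|\G(x)\cap\G_{i-1}(v)\cap\G_{i-1}(v')|=[i-2]+q^{i-2}s.
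\]
In particular, two planes $w,w'$ with a common line satisfy $|\bar w\cap\bar w'|\equiv 1\pmod q$.
\end{lemma}
\pf Let $A$ denote the adjacency matrix, $J$ the all-ones matrix, and $\Phi$ the matrix with entries $q^{-\partial(y,z)}$. Using $c_j=[j]$ and $b_j=k-[j]$ we find $A\Phi=q[D-2]\Phi+(1+q^{-1})J$. Also $\Phi$ is a polynomial in $A$. So on the vectors with coordinate sum zero, $\Phi$ acts as a scalar multiple of an orthogonal projection.

View the vertices as basis vectors. Let $P$ denote the sum of $\G(x)\cap\G_{i-1}(v)$ and let $L$ denote the sum of $\G(v)\cap\G_{i-1}(x)$. Each term of $P$ is at distance $i-2$ from $[i-1]$ terms of $L$, and at distance $i$ from the others. Put $\xi=P-L$ and $\eta=q[i-2](x-v)$. We compute
\[
\xi^t\Phi\xi=\xi^t\Phi\eta=\eta^t\Phi\eta=2[i][i-2](1-q^{2-i}).
\]
Therefore $\Phi\xi=\Phi\eta$. Let $t$ denote the cardinality in the lemma statement. Comparing $v'$-coordinates,
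\[
tq^{1-i}+([i]-t)q^{-1-i}-sq^{-1}-([i]-s)q^{-3}=q[i-2](q^{-i}-q^{-2}).
\]
Solve for $t$ to get the result. \epf

\begin{lemma}\label{lem:gate}
With reference to Definition \ref{def:setup}, each vertex has a unique nearest vertex in each quad.
\end{lemma}
\pf Suppose a vertex $v$ has two nearest vertices $y,z$ in a quad, at distance $i$, with $i$ minimal. Then $\partial(y,z)=2$. All common neighbors of $y,z$ lie in the quad, so they are at distance $i+1$ from $v$. Hence $i\ne1$, and $i\neq 2$ by the flat case of Lemma \ref{lem:few}. For $i\geq3$, Lemma \ref{lem:bal} gives a neighbor of $v$ at distance $i-1$ from both $y$ and $z$. This contradicts the minimality of $i$. \epf

\section{The three new families}

\begin{lemma}\label{lem:genflat}
For any twist $F$, each edge of $\G(F)$ at a generator $W$ is flat.
\end{lemma}
\pf Let $f\in F_W$ and let $W'$ denote a generator adjacent to $W$. Then $W,W'$ form a quad together with the $2q$ pairs over $W$ or $W'$ that agree with $f$ on $W\cap W'$. These quads show that the edge joining $W$ and $(W,f)$ is flat. A path of generators $W',W,W''$ lies in the quad formed by the generators that contain $W'\cap W''$. So every path of length $2$ with middle vertex $W$ is flat. \epf

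\noindent The quads in this proof identify $\G(W)$ with the projective completion of the affine space $F_W$. Each line of this projective space is the point set of $q$ lines at $W$.

\begin{lemma}\label{lem:nonflat}
For $q$ even, the graph $\G(F^0)$ has a vertex $x$ and a line $u$ at $x$ such that no other line at $x$ has point set $\bar u$.
\end{lemma}
\pf Let $R=\langle e_3,\ldots,e_n\rangle$. For $a,c\in\F^2$ define the singular vector
\[
v(a,c)=a_1(c_1e_1+c_2e_2)+a_2(c_2e'_1+c_1e'_2).
\]
The generators that contain $R$ are $W_a=R+v(a,\F^2)$ and $W^c=R+v(\F^2,c)$, for nonzero $a,c$. For $r,\tilde r\in R$ we have
\[
\beta\bigl(r+v(a,c),\ \tilde r+v(\tilde a,\tilde c)\bigr)=a_1\tilde a_2(c_1\tilde c_2+c_2\tilde c_1).
\]
So $(W^c,0)$ is always a vertex, and $(W_a,0)$ is a vertex if and only if $a_1a_2=0$. Put $x=(W_{(1,0)},0)$ and $u=(W_{(0,1)},0)$. Then $\bar u$ consists of the $q+1$ vertices $(W^c,0)$. A vertex adjacent to all of these has the form $(W_a,f)$. Here $f=0$, since $W_a$ is the union of the spaces $W_a\cap W^c$. So that vertex is $x$ or $u$. \epf

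\noindent{\it Proof of Theorem \ref{thm:new}:} The halved graphs of $D_D(q)$ are the half dual polar graphs, and its graphs $\G^2_D(x_0)$ are the alternating forms graphs. These are $Q$-polynomial \cite[Sections 9.4, 9.5]{BCN}. By Theorems \ref{thm:C}(ii) and \ref{thm:drg}, it remains to show that our graphs are not vertex-transitive. Let $x,u$ be as in Lemma \ref{lem:nonflat}.

(i) Some edge at $x$ is not flat. Now use Lemma \ref{lem:genflat}.

(ii) Take the halved graph that contains $x$. It also contains a generator $W$. The neighborhood of a vertex consists of the lines at that vertex. Call two lines {\it twins} whenever they have the same closed neighborhood in the graph induced on the lines. At $W$ every plane is nondegenerate by Lemma \ref{lem:few}, so two lines are adjacent if and only if they have a common point. Hence each line at $W$ has a twin. Now let $u'\ne u$ denote a line at $x$, and pick $p\in\bar u\setminus\bar u'$. All $k-1$ lines through $p$ are in the closed neighborhood of $u$. Only $c_3-1$ of them are in the closed neighborhood of $u'$. So $u$ has no twin.

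(iii) Pick distinct $y,z\in\bar u$ and a second line $u'$ through them. Since $\bar u\ne\bar u'$, some plane contains $u,u'$. Extend a geodesic from $x$ through this plane to a vertex $x_0\in\G_D(x)$. For the last step there are $q^{D-1}$ choices, of which at most $[D-1]$ are generators. So we may take $x_0$ to be a pair. By Theorem \ref{thm:drg} the graph $\Sigma=\G^2_D(x_0)$ then contains a generator $W$.

Let $v$ denote a vertex of $\Sigma$. For each point $p$ at $v$, the lines through $p$ that lie in $\Sigma$ form a clique $K_p$ of size $q^{D-1}-1$ in $\Sigma(v)$. First take $v=W$. By Lemma \ref{lem:gate}, each line of the projective space $\G(W)$ is the point set of exactly $q-1$ vertices of $\Sigma(W)$. Pairwise meeting lines of a projective space are concurrent or coplanar, and $(q-1)[3]<q^{D-1}-1$. So the $K_p$ are the only cliques of their size in $\Sigma(W)$, and any two of them have $q-1$ vertices in common. Next take $v=x$. We have $u,u'\notin\Sigma$, so $|K_y\cap K_z|\le q-2$. Therefore $\Sigma(W)$ and $\Sigma(x)$ are not isomorphic. \epf

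\section{Flat edges}

We turn to Theorem \ref{thm:main}. In Sections 7--10 we adopt the assumptions of Definition \ref{def:setup}. We first show that an edge which is nearly flat is flat.

\begin{lemma}\label{lem:nearly}
Let $xe$ denote an edge that is not flat. Then there are at least $[D-1]=(k-1)/q$ points $p$ at $x$ such that the path $e,x,p$ is not flat.
\end{lemma}
\pf Let $I$ denote the set of these points and pick $p\in I$. Let $l,l'$ denote lines through $e,p$ with $\bar l\neq\bar l'$. Let $m$ denote a line through $p$ that misses $e$. We claim that $m$ has a second point in $I$.

Suppose not. Let $r_1,\ldots,r_q$ denote the other points of $m$, and let $S_j$ consist of the $q$ points other than $e$ on the lines through $e,r_j$. The $S_j$ are pairwise disjoint, and disjoint from $\bar l$ and $\bar l'$. Choose a plane $w$ containing $l,m$ and a plane $w'$ containing $l',m$. By Lemma \ref{lem:few} both contain every $S_j$. So $\bar w=\bar l\cup\bigcup_j S_j$ and $\bar w'=\bar l'\cup\bigcup_j S_j$. Now $|\bar w\cap\bar w'|=q^2+|\bar l\cap\bar l'|$, with $2\le|\bar l\cap\bar l'|\le q$. This contradicts Lemma \ref{lem:bal}, and the claim is proved.

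There are $k-1-q$ choices for $m$, and each point other than $p$ is on at most $q$ of them. So $|I|\geq 1+(k-1-q)/q$. \epf

\noindent We call a subgraph {\it closed} whenever it contains all common neighbors of any two of its vertices. A {\it hex} is a subgraph that is regular of valency $[3]$ and has $[4]$ vertices of each color. Since $[3]([3]-1)=([4]-1)c_2$, every hex is closed.

Let $xe$ denote a flat edge. The sets $\bar l\setminus\{e\}$, for the lines $l$ through $e$, partition the points other than $e$. We call these sets {\it rays}. Each ray has $q$ points, and a line that misses $e$ meets each ray at most once.

\begin{lemma}\label{lem:hex}
Let $xe$ denote a flat edge.
\begin{enumerate}
\item[\rm (i)] Any two rays lie in a unique hex through $xe$. The points of this hex are $e$ and the points of $q+1$ rays. The hex has $q^3$ planes, each containing all these points.
\item[\rm (ii)] Assume the path $y,x,z$ is not flat. Then each closed subgraph that contains $y,z$ also contains $e$.
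\end{enumerate}
\end{lemma}
\pf (i) Let $\mathcal L$ denote the set of $q^3$ lines that meet both rays. Let $\mathcal P$ denote the set of planes that contain $e$ and both rays. By Lemma \ref{lem:few}, a plane through $e$ consists of $e$ and $q+1$ rays, and each of its $q^2$ lines that miss $e$ meets all of these rays. So each member of $\mathcal P$ contains $q^2$ members of $\mathcal L$. Also each member of $\mathcal L$ lies in $q^2$ members of $\mathcal P$, and these all have the same point set.

Two lines have at most $q+1$ common neighbors. So each connected component of the graph induced on $\mathcal L\cup\mathcal P$ has at least
\[
1+q^2(q^2-1)/(q+1)>q^3/2
\]
lines. Hence this graph is connected, and all planes in $\mathcal P$ have the same point set $H$. Applying this to each pair of rays in $H$, we find that every line with two points in $H$ lies in $H$, and lies in $q^2$ members of $\mathcal P$. The subgraph formed by $x$, the points of $H$, the lines in $H$, and $\mathcal P$ is therefore regular of valency $[3]$. It has $[3]+q^3=[4]$ vertices of each color, so it is a hex. Any closed subgraph that contains $xe$ and the two rays contains $\mathcal L$, then $H$, then the lines in $H$, and then $\mathcal P$. This gives the uniqueness.

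(ii) The points $y,z$ lie in different rays. The subgraph contains $x$, two lines $u,u'$ through $y,z$ with $\bar u\ne\bar u'$, and the points of $u,u'$. By (i) these lines meet the same $q+1$ rays. So the subgraph contains two points of one ray. It therefore contains a line through these two points, and so it contains $e$. \epf

\section{Every vertex lies on a flat edge}

In this section we prove the following theorem.

\begin{theorem}\label{thm:flat}
Assume $D$ exceeds a suitable absolute constant. Then every vertex of $\G$ lies on a flat edge.
\end{theorem}

\noindent We write $X\lesssim X'$ whenever $X\le q^CX'$ for an absolute constant $C$. We will make finitely many estimates of the form $X\lesssim k^a$. Since $k>q^{D-1}$, we may take $D$ so large that each of them implies $X<k^{a+0.01}$.

Let $Z$ denote the set of vertices that lie on no flat edge. Until the end of the section we assume $Z\ne\emptyset$.

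\begin{lemma}\label{lem:choose}
There exists $x\in Z$ with the following property. The number of pairs $(o,u)\in\G(x)\times\G_2(x)$ such that $u$ is a degenerate plane at $o$ is $\lesssim k^2$.
\end{lemma}
\pf For adjacent vertices $o,x$ let $N(o,x)$ denote the number of degenerate planes at $o$ that contain the point $x$. We estimate the sum of $N(o,x)$ over all $x\in Z$ and $o\in\G(x)$. By Lemma \ref{lem:few}, the terms with $o\in Z$ contribute $\lesssim|Z|k^2$.

Suppose $o\notin Z$ and let $oe$ denote a flat edge. Note that $e\ne x$. A degenerate plane at $o$ is adjacent to two lines through some two points. A hex through $oe$ contains these two points. Being closed, it contains the plane. At most $k$ hexes through $oe$ contain $x$, so $N(o,x)\le q^3k$. Thus the whole sum is $\lesssim|Z|k^2$, and the result follows by averaging. \epf

\noindent Fix $x$ as in Lemma \ref{lem:choose}. Points, lines and planes are at $x$ unless we say otherwise. For a line $u$, let $\omega(u)$ denote the number of degenerate planes that contain $u$, plus the number of points $o$ such that $u$ is a degenerate plane at $o$. By Lemmas \ref{lem:few} and \ref{lem:choose},
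\begin{equation}\label{eq:omega}
\sum_u\omega(u)\lesssim k^2 .
\end{equation}
For a point $p$, let $\Lambda(p)$ denote the set of ordered pairs $(r,r')$ such that $p,r,r'$ are distinct points of some line. We have $k-1\le|\Lambda(p)|\le q^2k$.

\begin{lemma}\label{lem:persp}
Let $u,u'$ denote lines through distinct points $y,z$, and let $p\in\bar u\setminus\{y,z\}$. Then the number of pairs in $\Lambda(p)$ that lie in no $\Lambda(p')$ with $p'\in\bar u'$ is $\lesssim 1+\omega(u)+\omega(u')$.
\end{lemma}
\pf Let $(r,r')\in\Lambda(p)$ and choose a line $l$ through $p,r,r'$. At several steps we discard some pairs $(r,r')$.

Discarding $\lesssim1$ pairs, we may assume $\bar l\ne\bar u$. Choose a plane $v$ containing $u,l$. Discarding $\lesssim\omega(u)$ pairs, we may assume that $v$ is nondegenerate. In $v$ let $m$ denote the line through $y,r$ and let $m'$ denote the line through $z,r'$. These meet in a single point $o$, and $o\notin\bar u$.

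Given $o$, there are $q^2$ possibilities for $v$. So after discarding $\lesssim1+\omega(u')$ pairs, we may assume that $o\notin\bar u'$ and that $u'$ is a nondegenerate plane at $o$. At $o$ the vertices $m,m'$ are points of the plane $u'$. Therefore $m,m',u'$ have a common neighbor $v'$. Since $\bar m\cap\bar m'\cap\bar u'=\emptyset$, the vertex $v'$ is a plane at $x$. It contains $r,r'$. Discarding $\lesssim\omega(u')$ pairs, we may assume that $v'$ is nondegenerate. Then $r,r'\notin\bar u'$, and the line of $v'$ through $r,r'$ meets $u'$ in a point $p'$. So $(r,r')\in\Lambda(p')$. \epf

\noindent For points $p,p'$ write $p\approx p'$ whenever $|\Lambda(p)\cap\Lambda(p')|\geq k^{0.9}$. This relation is reflexive and symmetric. A given pair lies in $\Lambda(p')$ for at most $q^2$ points $p'$. So each point is related to $\lesssim k^{0.1}$ points.

Call a line $u$ {\it clean} whenever $\omega(u)\le k^{0.8}$ and no point is related to two distinct points of $u$. By (\ref{eq:omega}), the number of unclean lines is $\lesssim k^{1.2}$. Call a point {\it clean} whenever it is on at most $k^{0.8}$ unclean lines. The number of unclean points is $\lesssim k^{0.4}$.

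\begin{lemma}\label{lem:class}
The following hold.
\begin{enumerate}
\item[\rm (i)] Let $u,u'$ denote clean lines with at least two common points, and let $p\in\bar u$. Then exactly one $p'\in\bar u'$ satisfies $p\approx p'$. Moreover $|\Lambda(p)\setminus\Lambda(p')|\lesssim k^{0.9}$.
\item[\rm (ii)] If $p,p'$ are clean and $p\approx p'$, then $|\Lambda(p)\setminus\Lambda(p')|\lesssim k^{0.9}$.
\item[\rm (iii)] On the clean points $\approx$ is an equivalence relation, and each class has at most $q$ points.
\end{enumerate}
\end{lemma}
\pf (i) At most one point of $u'$ is related to $p$, since $u'$ is clean. If $p\in\bar u'$ then take $p'=p$. Otherwise apply Lemma \ref{lem:persp}, and note that the points of $u'$ not related to $p$ account for $\lesssim k^{0.9}$ pairs.

(ii) Only $\lesssim k^{0.8}$ pairs lie on an unclean line through $p$ or $p'$. So some pair in $\Lambda(p)\cap\Lambda(p')$ lies on a clean line through $p$ and on a clean line through $p'$. Apply (i).

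(iii) Transitivity follows from (ii). Suppose a class contains $q+1$ distinct points. By (ii) there exists a pair $(r,r')$ that lies in $\Lambda(p)$ for each of these points $p$, and lies on no unclean line through any of them. There are only $q$ lines through $r,r'$. So two of the points lie on one clean line, a contradiction. \epf

\noindent From now on a {\it class} is an equivalence class from Lemma \ref{lem:class}(iii). Call a line $u$ {\it sound} whenever the following hold:
\begin{enumerate}
\item[(a)] $u$ and its points are clean;
\item[(b)] for distinct $p,y,z\in\bar u$ and all $p'$ in the class of $p$, we have $(y,z)\in\Lambda(p')$;
\item[(c)] in each plane containing $u$, any two points of the same class are joined by exactly one line.
\end{enumerate}
Condition (a) fails for $\lesssim k^{1.4}$ lines. By Lemma \ref{lem:class}, condition (b) fails for $\lesssim k^{1.9}$ lines. By Lemma \ref{lem:few}, condition (c) fails for $\lesssim k$ lines.

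The points of a sound line $u$ lie in distinct classes $T_0,\ldots,T_q$. We call a sound line $u$ {\it generic} whenever every line that meets two of these classes is sound. Each unsound line prevents $\lesssim1$ lines from being generic. Therefore
\begin{equation}\label{eq:generic}
\text{the number of lines that are not generic is }\lesssim k^{1.9}.
\end{equation}

\begin{lemma}\label{lem:cone}
Let $u$ denote a generic line, with classes $T_0,\ldots,T_q$. Let $w$ denote a plane that contains $u$ and a point of $\bigl(\bigcup_i T_i\bigr)\setminus\bar u$. Then each $T_i$ has $q$ points. Moreover $w$ has a point $e$ such that the lines of $w$ through $e$ have the point sets $T_i\cup\{e\}$ $(0\le i\le q)$.
\end{lemma}
\pf Call a line a {\it circle} whenever it meets every $T_i$. Each circle is sound.

We first show that each line which meets two of the $T_i$ is a circle. A line that has two points in common with a circle is sound, and so is a circle by Lemma \ref{lem:class}(i). Now consider a circle, a point $a\in T_i$, and a point $y\notin T_i$ of the circle. By (b), some line contains $a$, $y$ and another point of the circle. So there is a circle through $a,y$. Using this twice, we get a circle through any two points from distinct $T_i$. The assertion follows.

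Next we show that in $w$, each line $l$ that is not a circle meets each circle $c$ exactly once. We have seen that they meet at most once. Suppose they do not meet, and let $p\in\bar l$. There are $c_3-1=q(q+1)$ lines through $p$ at distance $2$ from $c$. They include $l$, and they include all the lines through $p$ that meet $c$. The sizes of their intersections with $\bar c$ therefore add up to $q(q+1)$. Since $l$ contributes $0$, another of these lines meets $c$ at least twice, and so is a circle. Hence $p\in\bigcup_i T_i$. This holds for all $q+1$ points of $l$, and $|T_i|\le q$. So $l$ meets two of the $T_i$, a contradiction.

Let $N$ denote the number of circles in $w$. Let $S_i$ denote the set of points of $T_i$ that lie on these circles. By assumption $w$ contains a point $p'\in T_i\setminus\bar u$ for some $i$. By (c), exactly one line of $w$ joins $p'$ to the point of $u$ in $T_i$. Any other line of $w$ through $p'$ is a circle, since otherwise it would meet $u$ in a point of another class. So $|S_i|\geq2$.

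Consider any $j$ such that $|S_j|\geq2$. A line of $w$ that meets $S_j$ and is not a circle meets no other $T_h$. Since it meets every circle of $w$, it contains $S_j$. By (c) there is exactly one such line $l_j$. So each point of $S_j$ is on $q$ circles of $w$, and $N=q|S_j|\geq 2q$. On the other hand $|S_j|=1$ would give $N\le q+1<2q$. Therefore $|S_j|\geq2$ for all $j$.

Each line of $w$ that is not a circle meets $u$, so it is one of $l_0,\ldots,l_q$. Hence $N=q^2$ and $|S_j|=q$. Now $S_j=T_j$, and $w$ has exactly one point $e$ outside $\bigcup_j T_j$. It follows that $\bar l_j=T_j\cup\{e\}$. \epf

\noindent{\it Proof of Theorem \ref{thm:flat}:} By (\ref{eq:generic}) there exists a point $y$ that is on $\lesssim k^{0.9}$ nongeneric lines. The edge $xy$ is not flat, since $x\in Z$. By Lemma \ref{lem:nearly} there exist a point $z$ and a generic line $u$ through $y,z$ such that $y,x,z$ is not flat. Choose a line $u'$ through $y,z$ with $\bar u'\ne\bar u$. By Lemma \ref{lem:class}(i), $u'$ meets the same classes as $u$. So Lemma \ref{lem:cone} applies to a plane containing $u,u'$. We find that the class $T$ of $y$ has $q$ points, and that there is a line $l$ with $\bar l=T\cup\{e\}$ for some point $e$.

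For each line $l'$ through $e$ with $\bar l'\ne\bar l$, choose a plane $w$ containing $l,l'$, and a line $m\ne l$ of $w$ through $y$. Given $m$ there are at most $q$ possibilities for $w$, and then at most $q$ for $l'$. So $m$ is generic for all but $\lesssim k^{0.9}$ lines $l'$. For such $l'$ we apply Lemma \ref{lem:cone} to $m$ and $w$. By (c), the only line of $w$ that contains $T$ is $l$. So the point given by that lemma is $e$, and $\bar l'\setminus\{e\}$ is a class.

Consequently, for all but $\lesssim k^{0.9}$ points $r$, every line through $e,r$ consists of $e$ and the class of $r$. For these $r$ the path $e,x,r$ is flat. By Lemma \ref{lem:nearly} the edge $xe$ is flat. This contradicts $x\in Z$. \epf

\section{Two types of vertices}

From now on we assume that $D\geq13$ and that $D$ is large enough for Theorem \ref{thm:flat}. We will use the following known characterizations. They come from Cameron's description of the dual polar spaces \cite{Cam} and the classification of polar spaces \cite{Tits}; see also \cite{BW} and \cite[Section 9.4]{BCN}.

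\begin{theorem}\label{thm:cam}
Let $\Delta$ denote a connected graph and let $m\geq4$.
\begin{enumerate}
\item[\rm (i)] Assume $\Delta$ is bipartite and regular of valency $[m]$. Assume that any two vertices at distance $2$ have exactly $q+1$ common neighbors and lie in a quad, and that each vertex has a unique nearest vertex in each quad. Then $q$ is a prime power and $\Delta\cong D_m(q)$. Each nonempty convex subgraph of $D_m(q)$ consists of the generators that contain some singular subspace.
\item[\rm (ii)] Assume $\Delta$ is distance-regular with diameter $m$, $c_i=[i]$ and $a_i=(q-1)[i]$. Assume each edge lies in a clique of size $q+1$. Then $q$ is a prime power and $\Delta$ is isomorphic to $B_m(q)$ or $C_m(q)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:two}
If two edges at a vertex $x$ are flat, then all edges at $x$ are flat.
\end{lemma}
\pf Let $xe$, $xf$ be flat and let $S$ denote the point set of the lines through $e,f$. Let $y$ denote a point not in $S$. If $y,x,z$ is not flat, then by Lemma \ref{lem:hex}(ii) the hex through $xe$ that contains $y,z$ also contains $f$. Only one hex through $xe$ contains $y,f$. So there are fewer than $[3]$ such $z$, and $xy$ is flat by Lemma \ref{lem:nearly}. A path $y,x,z$ with $y,z\in S$ is flat too. The result follows. \epf

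\noindent We say that $x$ has {\it type I} whenever all edges at $x$ are flat, and {\it type II} otherwise. By Theorem \ref{thm:flat} and Lemma \ref{lem:two}, a vertex $x$ of type II lies on a unique flat edge. We denote the other end of this edge by $x'$.

\begin{lemma}\label{lem:inquad}
Let $\mathcal Q$ denote a quad that contains a flat edge, and let $v\in\mathcal Q$ have type II. Then $v'\in\mathcal Q$.
\end{lemma}
\pf By Lemma \ref{lem:hex}(i) there are $([D-1]-1)/q=[D-2]$ hexes that contain $\mathcal Q$, and any two of them meet in $\mathcal Q$. Each contains $q^2$ neighbors of $v$ outside $\mathcal Q$. Since $q^2[D-2]=k-q-1$, every neighbor of $v$ outside $\mathcal Q$ lies in exactly one of these hexes.

Suppose $v'\notin\mathcal Q$, and let $p\in\mathcal Q$ be adjacent to $v$. If $p,v,r$ is not flat then $r\notin\mathcal Q$, and by Lemma \ref{lem:hex}(ii) the hex containing $\mathcal Q$ and $r$ contains $v'$. So there are at most $q^2$ such $r$. By Lemma \ref{lem:nearly} the edge $vp$ is flat, a contradiction. \epf

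\begin{theorem}\label{thm:pure}
If all vertices have type I, then $q$ is a prime power and $\G\cong D_D(q)$. If all vertices have type II, then $q$ is an odd prime power and $\G$ is the Hemmeter graph.
\end{theorem}
\pf The first assertion follows from Lemma \ref{lem:gate} and Theorem \ref{thm:cam}(i).

Assume all vertices have type II. Then $x\mapsto x'$ is an involution that swaps the color classes. Let $y\neq x'$ be adjacent to $x$. By Lemma \ref{lem:inquad} the quad through $x',x,y$ is invariant under this involution. In particular $x',y'$ are adjacent, so the involution is an automorphism. Therefore $\G$ is the extended bipartite double of the quotient graph $\Delta$. The images of these quads show that each edge of $\Delta$ lies in a clique of size $q+1$.

Let $y,z$ denote vertices at distance $i$ in $\Delta$. Let $c$ (resp.\ $a$) denote the number of neighbors of $z$ at distance $i-1$ (resp.\ $i$) from $y$. In $\G$ the vertices $z^+,z^-$ are at distances $i,i+1$ from $y^+$, in some order. Counting their neighbors closer to $y^+$, we obtain $c=[i]$ and $1+c+a=[i+1]$. So $\Delta$ satisfies the assumptions of Theorem \ref{thm:cam}(ii), with $m=D-1$. We cannot have $\Delta\cong B_{D-1}(q)$, since all vertices of $D_D(q)$ have type I. So $\Delta\cong C_{D-1}(q)$ and $q$ is odd. \epf

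\section{The case in which both types occur}

In this section we assume that $\G$ has vertices of both types. Let $Y$ denote the subgraph induced on the vertices of type I, and put $n=D-1$.

\begin{lemma}\label{lem:Y}
The integer $q$ is a prime power and $Y\cong D_n(q)$. For each $x\notin Y$ we have $x'\in Y$. If $x,y\notin Y$ are adjacent then so are $x',y'$. A quad that meets $Y$ either lies in $Y$ or meets $Y$ in an edge.
\end{lemma}
\pf Let $\mathcal Q$ denote a quad that meets $Y$. Suppose two of its vertices of one color are in $Y$. Then each of its vertices of the other color lies on two flat edges, and it follows that $\mathcal Q\subseteq Y$. Otherwise, pick $W\in\mathcal Q\cap Y$ and a second vertex $v\in\mathcal Q$ of the same color. By Lemma \ref{lem:inquad} we have $v'\in\mathcal Q$. The edges $v'v$, $v'W$ are flat, so $v'\in Y$. This proves the last assertion.

Let $S$ denote the set of ends of the edges between $Y$ and its complement. Then $S\ne\emptyset$. Each such edge is flat, and each quad through it meets $Y$ in an edge and so lies in $S$. These quads contain all the neighbors of the two ends. Since $\G$ is connected, $S$ contains every vertex. So $x'\in Y$ for all $x\notin Y$. Also each $W\in Y$ has a neighbor $x\notin Y$. Each of the $[n]$ quads through $Wx$ contains exactly one neighbor of $W$ in $Y$. So $Y$ is regular of valency $[n]$.

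Let $x,y\notin Y$ be adjacent. The quad through $x',x,y$ contains $y'$, so $x',y'$ are adjacent. Thus the map that fixes $Y$ and sends each $x\notin Y$ to $x'$ does not increase distances. Consequently $Y$ is connected and its distances are those of $\G$. Each path of length $2$ in $Y$ lies in a quad, and this quad lies in $Y$. Now apply Lemma \ref{lem:gate} and Theorem \ref{thm:cam}(i). \epf

\noindent We identify $Y$ with $D_n(q)$. In a graph $D_m(q)$, let two vertices at distance $2$ be equidistant from a third. Then they have a common neighbor that is closer to the third. It follows that
\begin{equation}\label{eq:sc}
\text{each closed walk in $D_m(q)$ can be contracted using $4$-cycles.}
\end{equation}

\begin{theorem}\label{thm:mixed}
There exists a twist $F$ such that $\G\cong\G(F)$.
\end{theorem}
\pf Let $W\in Y$. Any two points at $W$ lie in a unique set $\bar u$, where $u$ is a line. By Lemma \ref{lem:hex}(i), any three noncollinear points lie in a subspace that is a projective plane. So $\G(W)$ is a projective space of order $q$ and dimension $n$. By Lemma \ref{lem:Y} the set $\G(W)\cap Y$ is a hyperplane. This hyperplane is the projective space of $W^*$, with $W'$ corresponding to the annihilator of $W\cap W'$. By the fundamental theorem of projective geometry, we can make $A_W=\G(W)\setminus Y$ an affine space over $W^*$ with this hyperplane at infinity. For a subspace $U\subseteq W$, let $A_W(U)$ denote the quotient of $A_W$ by the annihilator of $U$. This is an affine space over $U^*$.

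Let $W,W'\in Y$ be adjacent and put $H=W\cap W'$. The quads through $WW'$ that do not lie in $Y$ correspond to the elements of $A_W(H)$, and also to those of $A_{W'}(H)$. This gives a bijection
\[
\tau_{W'W}:A_W(H)\to A_{W'}(H).
\]
Vertices $x\in A_W$ and $y\in A_{W'}$ are adjacent if and only if their images correspond under $\tau_{W'W}$.

The set of all quads through $WW'$ is the point set of the quotient of $\G(W)$ by $W'$, and also of the quotient of $\G(W')$ by $W$. In both quotients the lines are given by the hexes through $WW'$. So $\tau_{W'W}$ extends to a collineation. The quads in $Y$ correspond to the hyperplanes of $H$, so this collineation induces the identity on the projective space of $H^*$. Hence $\tau_{W'W}$ is an affine map whose linear part is a scalar. In particular it induces a map $A_W(U)\to A_{W'}(U)$ for each $U\subseteq H$.

Let $W,W''\in Y$ be at distance $2$, and put $R=W\cap W''$. Let $x\in A_W$ and $z\in A_{W''}$. Each common neighbor of $x,z$ lies in $A_{W'}$ for one of the $q+1$ common neighbors $W'$ of $W,W''$. Each such $A_{W'}$ contains at most one. It contains one if and only if $\tau_{W''W'}\tau_{W'W}$ sends the image of $x$ in $A_W(R)$ to the image of $z$ in $A_{W''}(R)$. Since $c_2=q+1$, the map
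\begin{equation}\label{eq:hol}
\tau_{W''W'}\tau_{W'W}:A_W(R)\to A_{W''}(R)
\end{equation}
does not depend on $W'$. So the product of the scalars around any $4$-cycle is $1$. By (\ref{eq:sc}) we may rescale the action of each $W^*$ so that all the scalars are $1$.

Let $P$ denote a singular subspace of dimension $1$. The generators that contain $P$ form a graph $D_{n-1}(q)$. By (\ref{eq:sc}) and (\ref{eq:hol}), the maps $\tau$ identify the spaces $A_W(P)$ with one another consistently. Choose an origin, and so identify them all with $P^*$. For $x\in A_W$ let $f_x$ denote the homogeneous function on $W$ whose restriction to each $P\subseteq W$ is the image of $x$ in $P^*$. For $\phi\in W^*$ we have $f_{x+\phi}=f_x+\phi$. So $F_W=\{f_x\mid x\in A_W\}$ is a coset of $W^*$.

For adjacent $W,W'$, vertices $x\in A_W$ and $y\in A_{W'}$ are adjacent if and only if $f_x,f_y$ agree on $W\cap W'$. In particular $F_W$ and $F_{W'}$ have the same restriction to $W\cap W'$. Any two generators are joined by a path of generators that contain their intersection. So $F$ is a twist, and $\G\cong\G(F)$. \epf

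\section{The classification of the twists}

In this section we refer to Definition \ref{def:V}, with $n\geq 12$. We show that a twist is determined, modulo trivial twists, by its restriction to one subspace of dimension $4$.

Let $E$ denote the quadratic space of Definition \ref{def:V} with $n$ replaced by $2$. Let $\mathcal T$ denote the space of twists on $E$ modulo the trivial twists. Given an isometric embedding $\iota:E\to V$, each twist $F$ on $V$ restricts to a twist $\iota^*F$ on $E$.

\begin{lemma}\label{lem:indep}
The image of $\iota^*F$ in $\mathcal T$ does not depend on $\iota$.
\end{lemma}
\pf Let $p$ denote a singular vector orthogonal to $\iota E$, let $\phi\in E^*$, and define $\iota'v=\iota v+\phi(v)p$. We say that $\iota'$ is obtained from $\iota$ by a {\it move}. For singular $v\in E$ define
\[
h(v)=f(\iota'v)-f(\iota v)-\phi(v)f(p),
\]
where $f\in F_W$ and $W$ is a generator containing $\iota v$ and $p$. This expression vanishes for linear $f$, so it does not depend on the choices. For a generator $L$ of $E$, choose $W$ to contain $\iota L$ and $p$. Then $f\iota'-f\iota-h$ is linear on $L$. Hence $\iota'^*F-\iota^*F$ is trivial.

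It remains to connect any two embeddings by moves. Since $n\geq12$, some third embedding has its image orthogonal to both images. So we may assume that the two images are orthogonal. Let $(a,a')$ and $(b,b')$ denote the images of $(e_1,e'_1)$ under the two embeddings. Each step of
\[
(a,a'),\qquad(a+b,a'),\qquad(a+b,b'),\qquad(b,b')
\]
is a move, with $p=b$, $p=b'-a'$, $p=-a$ respectively. Now treat $(e_2,e'_2)$ in the same way. \epf

\noindent Let $\chi(F)\in\mathcal T$ denote the element from Lemma \ref{lem:indep}. The map $\chi$ is linear. By that lemma, $\chi(F)$ is fixed by every isometry of $E$.

\begin{lemma}\label{lem:inv}
The elements of $\mathcal T$ fixed by every isometry of $E$ form a space of dimension at most $1$. This space is zero if $q$ is odd.
\end{lemma}
\pf Identify $E$ with $\F^2\otimes\F^2$, equipped with the determinant form. The generators are the spaces $a\otimes\F^2$ and $\F^2\otimes c$. Let $M$ denote the space of homogeneous functions on $\F^2$, and let $\overline M$ denote its quotient by the linear functions. The space of twists on $E$ is $(M\otimes\overline M)\oplus(\overline M\otimes M)$, and the trivial twists form the image of $M\otimes M$. Subtracting the two projections to $\overline M\otimes\overline M$, we obtain an isomorphism $\mathcal T\cong\overline M\otimes\overline M$ of modules for $SL_2(q)\times SL_2(q)$.

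It therefore suffices to bound the fixed space of $SL_2(q)$ on $\overline M$. Each element of $\overline M$ has a unique representative $f$ that vanishes on both coordinate axes. If the element is fixed, then $f(\lambda s,\lambda^{-1}t)=f(s,t)$ for all nonzero $\lambda$. For odd $q$ take $\lambda=-1$ to get $f=0$. For even $q$ we get $f(s,t)=f(\sqrt{st},\sqrt{st})=\sqrt{st}\,f(1,1)$. \epf

\begin{lemma}\label{lem:triv}
The following are equivalent: {\rm (i)} $F$ is trivial; {\rm (ii)} $\chi(F)=0$; {\rm (iii)} every edge of $\G(F)$ is flat.
\end{lemma}
\pf (i)$\Rightarrow$(ii) This is clear.

(ii)$\Rightarrow$(iii) By Lemma \ref{lem:genflat} and the quads in its proof, it suffices to consider a path $(W_1,f_1),(W,f),(W_2,f_2)$ with $W_1\ne W_2$. Put $R=W_1\cap W_2$ and write $R^\perp=R\oplus\iota E$. Send each generator $L$ of $E$ to $R+\iota L$. Send each pair $(L,g)$ to the unique pair over $R+\iota L$ that agrees with $f$ on $R$ and with $g$ on $\iota L$. This embeds $\G(\iota^*F)$ in $\G(F)$, and the image contains our path. Since $\iota^*F$ is trivial, we may replace $V$ by $E$ and $F$ by the zero twist. Now $E=W_1\oplus W_2$ and $W=(W\cap W_1)\oplus(W\cap W_2)$. So $f_1,f,f_2$ are restrictions of a single $\phi\in E^*$. The pairs $(L,\phi|_L)$ form a quad that contains the path.

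(iii)$\Rightarrow$(i) By Theorem \ref{thm:drg}, Lemma \ref{lem:gate} and Theorem \ref{thm:cam}(i), we have $\G(F)\cong D_{n+1}(q)$. By the distance formulas in Theorem \ref{thm:drg}, the generators of $V$ form a convex subgraph $Y$ of diameter $n$. In $D_{n+1}(q)$ this subgraph consists of the generators through a singular $1$-space $P$. Choose a singular $1$-space that is not orthogonal to $P$. The generators through it form a subgraph disjoint from $Y$, and adjacency gives an isomorphism from $Y$ to this subgraph. Thus we obtain $f_W\in F_W$ for each $W$, such that $f_W,f_{W'}$ agree on $W\cap W'$ whenever $W,W'$ are adjacent. The generators through a given singular vector form a connected graph. So the $f_W$ are restrictions of one function $h$, and $F$ is trivial. \epf

\begin{theorem}\label{thm:twists}
If $q$ is odd then every twist is trivial. If $q$ is even then $\G(F)\cong\widetilde D_{n+1}(q)$ for every nontrivial twist $F$.
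\end{theorem}
\pf By Lemmas \ref{lem:inv} and \ref{lem:triv}, the space of twists modulo trivial twists has dimension at most $1$, and is zero for odd $q$. For even $q$ it is spanned by $F^0$, in view of Lemmas \ref{lem:nonflat} and \ref{lem:triv}. Now use the comments below Definition \ref{def:twist}. \epf

\noindent{\it Proof of Theorem \ref{thm:main}:} The graphs in (i)--(iii) are known to be bipartite and $Q$-polynomial, and so are those in (iv) by Theorem \ref{thm:new}.

Conversely, let $\G$ denote a bipartite $Q$-polynomial distance-regular graph with $D\geq D_0$ that is not listed in (i). By Theorem \ref{thm:C}(i), $\G$ is as in Definition \ref{def:setup}. If all vertices have the same type, then $\G$ is listed in (ii) or (iii) by Theorem \ref{thm:pure}. Otherwise $q$ is a prime power and $\G\cong\G(F)$ for a twist $F$, by Lemma \ref{lem:Y} and Theorem \ref{thm:mixed}. Some edge is not flat, so $F$ is nontrivial by Lemma \ref{lem:triv}. By Theorem \ref{thm:twists}, $q$ is even and $\G\cong\widetilde D_D(q)$. \epf

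\section{Suggestions for further research}

\begin{problem}\rm
Find the least $D_0$ for which Theorem \ref{thm:main} holds. Apart from the requirement $D\geq13$, we used the size of $D$ only in Theorem \ref{thm:flat}.
\end{problem}

\begin{problem}\rm
For large $D$, find all the distance-regular graphs that have the intersection numbers of a half dual polar graph or an alternating forms graph.
\end{problem}

\begin{problem}\rm
For the graphs in Theorem \ref{thm:new}(iii), find the tridiagonal pairs afforded by the subconstituent algebra at each sort of vertex. Describe the corresponding modules for the quantum affine algebra from \cite{IT}.
\end{problem}

\begin{thebibliography}{99}

\bibitem{BI} E. Bannai and T. Ito. {\it Algebraic Combinatorics I: Association Schemes}. Benjamin/Cummings, Menlo Park, 1984.

\bibitem{BCN} A. E. Brouwer, A. M. Cohen, and A. Neumaier. {\it Distance-Regular Graphs}. Springer, Berlin, 1989.

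\bibitem{BH} A. E. Brouwer and J. Hemmeter. A new family of distance-regular graphs and the $\{0,1,2\}$-cliques in dual polar graphs. {\it European J. Combin.} 13 (1992) 71--79.

\bibitem{BW} A. E. Brouwer and H. A. Wilbrink. The structure of near polygons with quads. {\it Geom. Dedicata} 14 (1983) 145--176.

\bibitem{CCKS} A. R. Calderbank, P. J. Cameron, W. M. Kantor, and J. J. Seidel. $\mathbb Z_4$-Kerdock codes, orthogonal spreads, and extremal Euclidean line-sets. {\it Proc. London Math. Soc.} 75 (1997) 436--480.

\bibitem{Cam} P. J. Cameron. Dual polar spaces. {\it Geom. Dedicata} 12 (1982) 75--85.

\bibitem{C1} J. S. Caughman IV. The last subconstituent of a bipartite $Q$-polynomial distance-regular graph. {\it European J. Combin.} 24 (2003) 459--470.

\bibitem{C2} J. S. Caughman IV. Bipartite $Q$-polynomial distance-regular graphs. {\it Graphs Combin.} 20 (2004) 47--57.

\bibitem{DK} E. R. van Dam and J. H. Koolen. A new family of distance-regular graphs with unbounded diameter. {\it Invent. Math.} 162 (2005) 189--193.

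\bibitem{DKT} E. R. van Dam, J. H. Koolen, and H. Tanaka. Distance-regular graphs. {\it Electron. J. Combin.} (2016) Dynamic Survey DS22.

\bibitem{Eg} Y. Egawa. Association schemes of quadratic forms. {\it J. Combin. Theory Ser. A} 38 (1985) 1--14.

\bibitem{Gr} R. L. Griess. Automorphisms of extra special groups and nonvanishing degree 2 cohomology. {\it Pacific J. Math.} 48 (1973) 403--422.

\bibitem{INT} T. Ito, K. Nomura, and P. Terwilliger. A classification of sharp tridiagonal pairs. arXiv:1001.1812.

\bibitem{ITT} T. Ito, K. Tanabe, and P. Terwilliger. Some algebra related to $P$- and $Q$-polynomial association schemes. arXiv:math/0406556.

\bibitem{IT} T. Ito and P. Terwilliger. Tridiagonal pairs and the quantum affine algebra $U_q(\widehat{sl}_2)$. arXiv:math/0310042.

\bibitem{IT2} T. Ito and P. Terwilliger. Distance-regular graphs and the $q$-tetrahedron algebra. {\it European J. Combin.} 30 (2009) 682--697.

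\bibitem{Mer} N. D. Mermin. Simple unified form for the major no-hidden-variables theorems. {\it Phys. Rev. Lett.} 65 (1990) 3373--3376.

\bibitem{Mik} \v S. Miklavi\v c. On bipartite $Q$-polynomial distance-regular graphs with diameter 9, 10, or 11. {\it Electron. J. Combin.} 25 (2018).

\bibitem{Ter} P. Terwilliger. A new inequality for distance-regular graphs. {\it Discrete Math.} 137 (1995) 319--332.

\bibitem{Tits} J. Tits. {\it Buildings of Spherical Type and Finite BN-Pairs}. Lecture Notes in Math. 386, Springer, Berlin, 1974.

\end{thebibliography}

\end{document}
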